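\documentclass[12pt]{amsart}
\usepackage[colorlinks=true,citecolor=blue,linkcolor=blue]{hyperref}
\usepackage{amsmath,amssymb}
\usepackage{a4wide}

\title[A monotonicity formula for fractional $p$-energies]{A monotonicity formula for fractional $p$-energies and applications to minimizing $W^{s,p}$-harmonic maps}
\author{Claude}
\date{Autonomous unpublished manuscript}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Sp}{\mathbb{S}}
\newcommand{\n}{\mathcal{N}}
\newcommand{\E}{\mathcal{E}}
\newcommand{\Q}{\mathcal{Q}}
\newcommand{\Hm}{\mathcal{H}}
\newcommand{\Lie}{\mathcal{L}}
\newcommand{\eps}{\varepsilon}
\newcommand{\aleq}{\lesssim}
\renewcommand{\div}{\operatorname{div}}
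\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\sing}{sing}

\begin{document}
\sloppy

\begin{abstract}
We prove a monotonicity formula for the Gagliardo energy $[u]_{W^{s,p}}^p$ on $\R^n$, for every $p\in(1,\infty)$ and $n-2<sp<n$. The formula comes from the second variation under radial deformations of the domain. It uses no extension to the half space, and it holds for arbitrary nonnegative interactions between $u(x)$ and $u(y)$. Among maps which are stable under such deformations the threshold $n-2$ is optimal: below it we find examples which spiral into a singular point.

In the range $n-2<sp<n$ we deduce the analogue of the theory of Schoen--Uhlenbeck, Hardt--Lin and Naber--Valtorta for minimizing $W^{s,p}$-harmonic maps into an arbitrary closed manifold. Firstly, small energy on one ball implies H\"older continuity. Secondly, blow-up sequences converge strongly and all tangent maps are homogeneous.

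Lastly, the singular set is discrete if $sp\geq n-1$. If $sp<n-1$, it is $1$-rectifiable and has locally finite length.
\end{abstract}

\maketitle
\tableofcontents

\section{Introduction}
The study of singularities of harmonic maps rests on a monotonicity formula. Let $\n\subset\R^N$ be a smooth compact manifold without boundary, let $1<p<n$, and let $u:\Omega\subset\R^n\to\n$ minimize $\int|du|^p$. Then
\begin{equation}\label{eq:localmono}
 \frac{d}{dr}\Big(r^{p-n}\int_{B(z,r)}|du|^p\Big)=p\,r^{p-n}\int_{\partial B(z,r)}|du|^{p-2}|\partial_r u|^2 .
\end{equation}
This identity bounds the scaled energy on small balls. It also forces the limits of $u(z+r\,\cdot)$ as $r\to0$, the tangent maps, to be homogeneous of degree zero. These two facts lead to the following theorem \cite{SU,HL,Luckhaus}.

\begin{theorem}[Schoen--Uhlenbeck, Hardt--Lin, Luckhaus]\label{th:HL}
A minimizing $p$-harmonic map into $\n$ is locally H\"older continuous outside a relatively closed set of Hausdorff dimension at most $n-\lfloor p\rfloor-1$. This set is discrete if $n-1\le p<n$.
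\end{theorem}

For $p=2$ the singular set is moreover rectifiable and has locally finite $\Hm^{n-3}$-measure. This is due to Naber and Valtorta \cite{NV}, after Simon \cite{Simon} had proved rectifiability for analytic targets.

We are concerned with the corresponding statements for $W^{s,p}$-harmonic maps, the critical points among $\n$-valued maps of
\begin{equation}\label{eq:energy}
 \int_{\R^n}\int_{\R^n}\frac{|u(x)-u(y)|^p}{|x-y|^{n+sp}}\,dx\,dy,\qquad s\in(0,1),\ p\in(1,\infty).
\end{equation}
Let us recall what is known.

\subsection*{The critical case $sp=n$}
Here the energy is scale invariant and no monotonicity formula is needed. Da Lio and Rivi\`ere \cite{DR} proved the regularity of half-harmonic maps from the line into spheres, and Schikorra \cite{Schikorra} treated $W^{s,n/s}$-harmonic maps into spheres. Mazowiecka and Schikorra \cite{MS} introduced fractional div-curl quantities in order to develop a theory parallel to the local one, and obtained H\"older continuity for homogeneous targets. We use their notation and pursue this program for $sp<n$, where singularities occur.

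\subsection*{The quadratic case $p=2$}
The Caffarelli--Silvestre extension \cite{CS} turns \eqref{eq:energy} into a local energy on $\R^{n+1}_+$, which satisfies a version of \eqref{eq:localmono}. This is the basis of the regularity theory of nonlocal minimal surfaces \cite{CRS}, and of the partial regularity theorems of Millot--Sire \cite{MSire} and Millot--Pegon--Schikorra \cite{MPS}. For quantitative refinements see He--Xiang--Zheng \cite{HXZ}. For quadratic energies with more general kernels, Kim, Nowak and Sire \cite{KNS} prove regularity assuming that the scaled energy is small on all balls.

\subsection*{The case $p\ne2$}
Now the extension no longer reproduces the energy. Vincent \cite{Vincent} records it as an open question to find a useful monotonicity formula. Working without one, Vincent proves that minimizers are H\"older continuous outside a set of dimension less than $n-sp$, provided that $sp$ is sufficiently close to $n$ and that sufficiently many homotopy groups of $\n$ vanish. This leaves open whether tangent maps are homogeneous and whether the singularities are isolated, even for $sp$ close to $n$.

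We answer these questions for all $p$, all $\n$, and $n-2<sp<n$. This is the range in which Theorem~\ref{th:HL} predicts point and line singularities. It contains all supercritical exponents in dimension two, and for $n\geq4$ it consists entirely of exponents $p>2$.

The identity \eqref{eq:localmono} comes from the first variation under deformations of the domain. Our observation is that in the nonlocal case the \emph{second} variation supplies the sign. The derivative of a suitably weighted scaled energy is a sum of second variations along radial vector fields, one for each spherical harmonic on $\Sp^n=\R^n\cup\{\infty\}$. Summing second variations over a family of vector fields is an idea of Lawson and Simons \cite{LS}. Second variations in the domain were used for nonlocal perimeters, to a different end, by Savin--Valdinoci \cite{SV} and Cinti--Serra--Valdinoci \cite{CSV}.

\subsection*{Outline of the article}
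In Section~\ref{s:mono} we state the monotonicity formula, Theorem~\ref{th:mono}, discuss the optimality of its range, and derive a Liouville theorem.

The next three sections concern minimizers. We prove partial regularity in Section~\ref{s:eps}, and compactness and the homogeneity of tangent maps in Section~\ref{s:tangent}. The main application is Theorem~\ref{th:sing} in Section~\ref{s:sing}: \emph{the singular set is discrete if $n-1\le sp<n$, and it is $1$-rectifiable with locally finite $\Hm^1$-measure if $n-2<sp<n-1$.}

Theorem~\ref{th:mono} is proved in Section~\ref{s:proof}, which is independent of Sections~\ref{s:eps}--\ref{s:sing}. The appendix contains the example below the threshold.

\section{Inner variations and the monotonicity formula}\label{s:mono}
Let $n\geq2$, $s\in(0,1)$, $p\in(1,\infty)$, and set
\[
 \kappa:=n-sp,\qquad \alpha:=\frac{n+sp}{2}>1,\qquad K(x,y):=|x-y|^{-2\alpha}.
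\]
\emph{Except in Proposition~\ref{pr:spiral} and its proof we assume $0<\kappa<2$.} Constants may depend on $n,s,p$ and $\n$. We write $B(r)=B(0,r)$, $(u)_B$ for the mean value on $B$, and $u_{z,r}(x)=u(z+rx)$. Homogeneous always means homogeneous of degree zero.

As in \cite{MS}, $d_su(x,y)=|x-y|^{-s}(u(x)-u(y))$, and $\div_s$ is the dual operation. Thus
\[
 \div_s(|d_su|^{p-2}d_su)[\varphi]=\iint|u(x)-u(y)|^{p-2}(u(x)-u(y))\cdot(\varphi(x)-\varphi(y))\,K\,dx\,dy .
\]
For $u:\R^n\to\R^N$ and $U\subset\R^n$ let $U^*:=(U\times\R^n)\cup(\R^n\times U)$ and
\[
 c_u(x,y):=|u(x)-u(y)|^p,\qquad e_u(x):=\int_{\R^n}c_uK\,dy,\qquad \E(u,U):=\iint_{U^*}c_uK .
\]
Then $\int_Ue_u\le\E(u,U)\le2\int_Ue_u$. The scaled energy and its supremum are
\[
 \theta_u(z,r):=r^{-\kappa}\int_{B(z,r)}e_u,\qquad m_u(z,r):=\sup\{\theta_u(y,t):B(y,t)\subset B(z,r)\}.
\]
By a standard covering argument, $\lim_{r\to0}\theta_u(z,r)=0$ at $\Hm^\kappa$-almost every point of an open set on which $e_u$ is locally integrable.

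Jensen's inequality gives the Poincar\'e inequality
\begin{equation}\label{eq:poincare}
 \|u-(u)_{B(1)}\|_*^p\aleq\theta_u(0,1),\qquad\text{where }\|g\|_*^p:=\int_{\R^n}\frac{|g(y)|^p\,dy}{(1+|y|)^{n+sp}} .
\end{equation}
In particular $m_u(z,r)$ controls $[u]_{BMO(B(z,r))}^p$, which we define as the supremum of $|B|^{-1}\int_B|u-(u)_B|^p$ over all balls $B\subset B(z,r)$.

\begin{lemma}\label{la:weak}
Let $R_j\to\infty$, and let $m_{v_j}(0,R_j)$ and $(v_j)_{B(1)}$ be bounded. Then a subsequence converges almost everywhere and in $\|\cdot\|_*$ to a map $v$ with $\sup\theta_v<\infty$. Moreover $\div_s(|d_sv_j|^{p-2}d_sv_j)\to\div_s(|d_sv|^{p-2}d_sv)$ as distributions.
\end{lemma}
\begin{proof}
By \eqref{eq:poincare} on dyadic balls, $\int_{|y|>R}|v_j|^p|y|^{-n-sp}\le CR^{-sp}(1+\log R)^p$ for $1\le R\le R_j$. The first claim follows from the compact embedding of $W^{s,p}$ into $L^p$ on balls and from Fatou's lemma. The second holds because a bounded sequence in $L^{p'}$ which converges almost everywhere converges weakly.
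\end{proof}

Let $X\in C_c^\infty(U,\R^n)$ have the flow $\Phi_t$, and let $\E(u,U)<\infty$. For $\phi=\phi(x,y)$ set
\[
 \Lie_X\phi:=\div_x(X(x)\phi)+\div_y(X(y)\phi).
\]
All derivatives of kernels are taken pointwise, off the diagonal. We have
\[
 \Lie_XK=\Big(\div X(x)+\div X(y)-2\alpha\frac{(X(x)-X(y))\cdot(x-y)}{|x-y|^2}\Big)K,\qquad |\Lie_X^2K|\aleq\|X\|_{C^2}^2K .
\]
By a change of variables, the first two derivatives of $t\mapsto\E(u\circ\Phi_{-t},U)$ at $t=0$ are
\[
 \delta\E_u(X):=\iint c_u\,\Lie_XK,\qquad \Q_u(X):=\iint c_u\,\Lie_X^2K .
\]
Observe that $\Q_u$ is a quadratic form. We call $u$ \emph{radially stable} in $B(R)$ if
\[
 \delta\E_u(fx)=0\quad\text{and}\quad\Q_u(fx)\geq0\qquad\text{for all }f\in C_c^\infty(B(R)),
\]
where $fx$ is the vector field $x\mapsto f(x)x$.

A map $u:\R^n\to\n$ is \emph{minimizing} in an open set $\Omega$ if, for every open $U\Subset\Omega$, the energy $\E(u,U)$ is finite and does not exceed $\E(v,U)$ for any $v:\R^n\to\n$ which equals $u$ outside $U$. In this case $\delta\E_u(X)=0\le\Q_u(X)$ for all $X\in C_c^\infty(\Omega,\R^n)$.

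Our formula involves an explicit weight. Let
\[
 w(x):=\frac1{1+|x|^2},\qquad\zeta(x,y):=|x-y|^2w(x)w(y),\qquad F(\zeta):=\int_0^\infty\frac{\zeta}{1+\lambda\zeta}\,\frac{d\lambda}{(1+\lambda)^\alpha},
\]
\[
 \Psi(x,y):=w(x)+w(y)+\frac\kappa2F(\zeta)+\big(w(x)+w(y)-1\big)\,\zeta F'(\zeta).
\]
The function $\Psi$ is continuous. Since $\zeta\le2(w(x)+w(y))$,
\begin{equation}\label{eq:psi}
 0\le\zeta F'(\zeta)\le F(\zeta)\le\frac{\zeta}{\alpha-1},\qquad|\Psi|\aleq w(x)+w(y),\qquad\Psi(x,x)=2w(x).
\end{equation}

\begin{theorem}[Monotonicity formula]\label{th:mono}
Let $n-2<sp<n$. There are $C_0$ and $k_0$, depending only on $n$ and $sp$, with the following property. Let $u:\R^n\to\R^N$ be radially stable in $B(2)$, and let $\theta_u(0,2)+[u]^p_{BMO(B(2))}\le\Lambda<\infty$. Then
\[
 \Theta(r):=r^{-\kappa}\iint_{B(1)^*}\Psi\Big(\frac xr,\frac yr\Big)\frac{|u(x)-u(y)|^p}{|x-y|^{n+sp}}\,dx\,dy+C_0\Lambda r^{2-\kappa}
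\]
is a nondecreasing $C^1$-function on $(0,1]$. More precisely, for $R\geq1$, $f\in C_c^\infty(B(R))$ and $r\le1/R$,
\begin{equation}\label{eq:mono}
 0\le\Q_{u_{0,r}}(fx)\le C(R)\,\|f\|_{C^{k_0}}^2\ r\,\Theta'(r).
\end{equation}
Moreover $|\Theta|\aleq\Lambda$, and
\begin{equation}\label{eq:morrey}
 \theta_u(0,r)\aleq\rho^{-\kappa}\,\theta_u(0,1)+\rho^{2-\kappa}\Lambda\qquad\text{for }0<r\le\rho\le1 .
\end{equation}
\end{theorem}

\begin{remark}
The proof does not use the form of $c_u$. It applies to every bounded, symmetric, nonnegative function $c(x,y)$, with $\sup c$ in place of the $BMO$-term. So Theorem~\ref{th:mono} holds for all energies $\iint G(u(x),u(y))K$ with a bounded symmetric $G\geq0$. An example is the $p$-th power of the distance in a compact metric space.
\end{remark}

The left-hand side of \eqref{eq:mono} plays the role of $\int|du|^{p-2}|\partial_ru|^2$ in \eqref{eq:localmono}.

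\begin{lemma}\label{la:rigid}
Let $V(x)=x$, or let $V$ be a nonzero constant vector field. Suppose that $v_j\to v$ in $L^p_{loc}(\R^n)$ and that $\Q_{v_j}(fV)\to0$ for every $f\in C_c^\infty(\R^n)$. Then $v$ is invariant under the flow $\Phi_t$ of $V$.
\end{lemma}
\begin{proof}
Write $D_x\phi=\div_x(V(x)\phi)$, and similarly $D_y$. If $f$ and $g$ have disjoint supports, then
\[
 \Q_{v_j}((f+g)V)-\Q_{v_j}((f-g)V)=8\iint c_{v_j}\,D_xD_y\big(f(x)g(y)K\big).
\]
Letting $j\to\infty$ we see that the distribution $(V(x)\cdot\nabla_x)(V(y)\cdot\nabla_y)c_v$ vanishes off the diagonal. The set of $(x,y)$ for which $V(x)$ and $x-y$ are linearly independent is open, has full measure, and is invariant under the flow in each variable. Integrating along both flows, we obtain for every $t$
\[
 c_v(x,y)+c_v(\Phi_tx,\Phi_ty)=c_v(\Phi_tx,y)+c_v(x,\Phi_ty)\qquad\text{for a.e. }(x,y).
\]
Put $y=x+h$, integrate in $x$ over a ball, and let $h\to0$ outside a null set. The left-hand side tends to $0$, and the right-hand side tends to $2\int|v\circ\Phi_t-v|^p$.
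\end{proof}

The restriction on $sp$ in Theorem~\ref{th:mono} is needed.

\begin{proposition}[Optimality of the threshold]\label{pr:spiral}
Let $sp<n-2$ and $p>n+sp+1$. There are a smooth manifold $\n\subset\R^N$, diffeomorphic to $\Sp^1\times\Sp^{n-1}$, and a $W^{s,p}$-harmonic map $u:\R^n\to\n$ with the following properties. It is smooth outside the origin and radially stable in every ball $B(R)$. Each $u_{0,r}$ is the composition of $u$ with a rotation of $\R^N$, but $u$ is not homogeneous.
\end{proposition}

No tangent map of this $u$ at the origin is homogeneous. By Lemma~\ref{la:rigid}, no bounded function $\Theta$ can therefore satisfy \eqref{eq:mono}. Every value of $sp$ in $(0,n-2)$ is allowed here. We do not claim that $u$ is minimizing. The endpoint $sp=n-2$, and the behavior of minimizers below it, are not settled in this article.

As a first application of Theorem~\ref{th:mono} we obtain a Liouville theorem for the fractional $p$-Laplace system.

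\begin{corollary}\label{co:liouville}
Let $v:\R^n\to\R^N$ solve $\div_s(|d_sv|^{p-2}d_sv)=0$ in $\R^n$, and let $\sup\theta_v<\infty$. Then $v$ is constant.
\end{corollary}
\begin{proof}
By mollification the equation can be tested with compactly supported $W^{s,p}$-maps. By convexity $v$ minimizes the energy among $\R^N$-valued maps, so it is radially stable. Hence Theorem~\ref{th:mono} applies to all $v_{0,R}$, with the same $\Lambda$. For $R=j^3$ there is $r\in[j^{-2},j^{-1}]$ with $r\Theta'(r)\aleq\Lambda/\log j$. This gives radii $R_j\to\infty$ such that $v_j:=v_{0,R_j}-(v)_{B(R_j)}$ satisfies $\Q_{v_j}(fx)\to0$ for all $f$. By Lemmas~\ref{la:weak} and \ref{la:rigid}, a subsequence converges to a homogeneous solution $g$.

Let $\chi\geq0$ be a radial cutoff function equal to $1$ on $B(1)$. Testing with $2\chi g$ gives
\[
 \iint(\chi(x)+\chi(y))\,c_gK=-\iint|g(x)-g(y)|^{p-2}\big(|g(x)|^2-|g(y)|^2\big)(\chi(x)-\chi(y))K .
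\]
In polar coordinates the substitution $(r\omega,r'\omega')\mapsto(r\omega',r'\omega)$ preserves $K\,dx\,dy$ and reverses the sign of the last integrand. So both sides vanish and $g$ is constant. Since its mean value on $B(1)$ is zero, $g=0$.

Testing the equation for $v_j$ with $\chi v_j$ and using H\"older's inequality, we find $\theta_{v_j}(0,1)\le C\|v_j\|_*\to0$. Now apply \eqref{eq:morrey} to $v_j$ with $r=1/R_j$. Letting $j\to\infty$ and then $\rho\to0$ we obtain $\theta_v(0,1)=0$, which means that $v$ is constant.
\end{proof}

The proofs of Theorem~\ref{th:mono} and Proposition~\ref{pr:spiral} are given in Section~\ref{s:proof} and Appendix~\ref{s:spiral}.

\section{Monotonicity and partial regularity of minimizing \texorpdfstring{$W^{s,p}$}{W(s,p)}-harmonic maps}\label{s:eps}

\begin{theorem}\label{th:eps}
Let $n-2<sp<n$. There are $\eps_0,\rho_0,\gamma,C>0$ such that every map $u:\R^n\to\n$ which is minimizing in $B(1)$, with $\theta_u(0,1)\le\eps_0$, satisfies $[u]_{C^{0,\gamma}(B(\rho_0))}\le C$.
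\end{theorem}

If $u$ is minimizing in $\Omega$, we denote by $\sing u$ the set of points of $\Omega$ which have no neighborhood on which $u$ is of class $C^{0,\gamma}$. It is relatively closed, and Theorem~\ref{th:eps} gives
\begin{equation}\label{eq:lower}
 \theta_u(z,r)>\eps_0\qquad\text{if }z\in\sing u\text{ and }B(z,r)\subset\Omega .
\end{equation}

We follow the blow-up scheme of Hardt--Kinderlehrer--Lin \cite{HKL}, which is also used in \cite{Vincent}. Since \eqref{eq:morrey} makes the energy small on all small balls, comparison maps can be built by mollification, as in \cite{SU}, whatever the topology of $\n$. Let $\pi$ be the nearest point projection onto $\n$. It is Lipschitz on a closed tubular neighborhood of $\n$. For Lipschitz $\chi:\R^n\to[0,1]$ we will use the product rule
\begin{equation}\label{eq:product}
 \E(\chi g,U)\le C\,\E(g,U)+C(\chi)\|g\|_{L^p(U)}^p .
\end{equation}

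\begin{lemma}\label{la:hybrid}
Let $1/h$ be a positive integer. There are $\eps(h),C(h)>0$ such that, if $u$ is minimizing in $B(3)$ and $m_u(0,3)\le\eps(h)$, then
\[
 \theta_u(0,1)\le Ch\,\theta_u(0,2)+C(h)\|u-(u)_{B(1)}\|_*^p .
\]
\end{lemma}
\begin{proof}
Let $a=(u)_{B(1)}$. Choose a layer $L=\{b-h<|x|<b\}\subset B(2)\setminus B(1)$ with $\int_Le_u\le h\int_{B(2)}e_u$, and let $\varrho=\frac12\dist(\cdot,\R^n\setminus L)$. For $|\xi|<1$ the map $x\mapsto x+\varrho(x)\xi$ is a $2$-bi-Lipschitz homeomorphism of $\R^n$ which is the identity outside $L$. By Jensen's inequality, the map
\[
 u'(x):=\frac{1}{|B(1)|}\int_{B(1)}u(x+\varrho(x)\xi)\,d\xi
\]
satisfies $\E(u',L)\aleq\E(u,L)$ and $\|u'-a\|_{L^p(L)}\aleq\|u-a\|_{L^p(L)}$.

Take a cutoff function $\chi\in C_c^\infty(B(b-h/3))$ equal to $1$ on $B(b-2h/3)$, and let $\bar u=a+(1-\chi)(u'-a)$. By \eqref{eq:poincare}, $a$ and $u'$ have distance at most $C\eps(h)^{1/p}$ from $\n$. Where $0<\chi<1$ we have $\varrho\geq h/6$, and hence $|u'-a|^p\aleq h^{-n}\eps(h)$. So for small $\eps(h)$ the map $\pi\circ\bar u$ is defined. It equals $u$ outside $B(b)$. By minimality and \eqref{eq:product},
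\[
 \E(u,B(b))\aleq\E(\bar u,L)+\int_{B(b-h)}\int_{|y|>b}|u(y)-a|^pK\,dy\,dx\aleq\E(u,L)+C(h)\|u-a\|_*^p .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:eps}]
Let $\Pi(a)$ be the orthogonal projection onto $T_a\n$. The variations $\pi(u+t\varphi)$ show that $\div_s(|d_su|^{p-2}d_su)$ vanishes on $\Pi(u)\varphi$. For $a,a'\in\n$ we have $|(I-\Pi(a))(a-a')|\aleq|a-a'|^2$. Thus, for $\varphi\in C_c^\infty(B(1),\R^N)$,
\begin{equation}\label{eq:EL}
 \big|\div_s(|d_su|^{p-2}d_su)[\varphi]\big|\aleq\int|\varphi|\,e_u .
\end{equation}

We claim that there are $\eps_1,\tau\in(0,1)$ such that, for minimizers in $B(1)$,
\begin{equation}\label{eq:decay}
 m_u(0,1)\le\eps_1\quad\Longrightarrow\quad m_u(0,\tau)\le\tfrac12m_u(0,1).
\end{equation}
Otherwise we take a counterexample for $\eps_1=\tau=1/j$ and rescale an offending ball to $B(1)$. We obtain minimizers $u_j$ in $B(j-1)$ and $\delta_j\to0$ with
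\[
 m_{u_j}(0,j-1)\le\delta_j^p<2\,\theta_{u_j}(0,1).
\]
By Lemma~\ref{la:weak} and \eqref{eq:EL}, a subsequence of $v_j=(u_j-(u_j)_{B(1)})/\delta_j$ converges in $\|\cdot\|_*$ to a map $v$ as in Corollary~\ref{co:liouville}. So $v=0$. Lemma~\ref{la:hybrid} now gives $\frac12\le Ch$ for every $h$, a contradiction. This proves \eqref{eq:decay}.

Let $\theta_u(0,1)\le\eps_0\le1$. For $|z|<\frac12$ we apply \eqref{eq:morrey} to $u_{z,1/4}$. Since $\n$ is bounded, $\Lambda\aleq1$. We obtain $m_u(0,\rho/4)\aleq\rho^{-\kappa}\eps_0+\rho^{2-\kappa}$. Choosing first $\rho$ and then $\eps_0$, we make $m_u(0,\rho/4)\le\eps_1$. Iterating \eqref{eq:decay} yields $\theta_u(z,r)\aleq r^{\gamma p}$ for $|z|,r<\rho/8$ and some $\gamma\in(0,1)$. We conclude by \eqref{eq:poincare} and Campanato's theorem.
\end{proof}

\section{Monotonicity and tangent maps of minimizing \texorpdfstring{$W^{s,p}$}{W(s,p)}-harmonic maps}\label{s:tangent}

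\begin{theorem}[Compactness]\label{th:compact}
Let $n-2<sp<n$. Let $u_j:\R^n\to\n$ be minimizing in $B(R_j)$, where $R_j\to\infty$, and let $m_{u_j}(0,R_j)\le M$. Then a subsequence converges almost everywhere to a map $v$, and
\[
 \iint_{B^*}|c_{u_j}-c_v|\,K\to0\qquad\text{for every ball }B .
\]
\end{theorem}

For $\kappa\le1$ we use a comparison argument. For $\kappa>1$ we study the defect measure, following Lin \cite{Lin}, and exclude it as in \cite{MSW,MPS} by Marstrand's theorem \cite[Theorem 14.10]{Mattila}: if a Radon measure has a positive and finite $\kappa$-dimensional density on a set of positive measure, then $\kappa$ is an integer.

\begin{proof}
After passing to a subsequence, $u_j\to v$ almost everywhere and $e_{u_j}dx\rightharpoonup\mu=e_v\,dx+\nu$. Here $\nu\geq0$ by Fatou's lemma, and $\mu(B(z,r))\le Mr^\kappa$. By Scheff\'e's lemma it suffices to show that $\nu=0$. The set
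\[
 \Sigma:=\{z:\mu(\overline{B(z,r)})\geq\eps_0r^\kappa\text{ for all }r>0\}
\]
is closed and has locally finite $\Hm^\kappa$-measure. By Theorem~\ref{th:eps}, $u_j\to v$ locally uniformly outside $\Sigma$.

\emph{Step 1: a folding map.} Let $\phi(x)=x$ on $A_0=\{|x|\geq1\}$, and let
\[
 \phi(x)=2^{\dist(\log_2|x|,\,2\mathbb Z)}\,\frac{x}{|x|}\qquad\text{for }0<|x|<1 .
\]
On $A_k=\{2^{-k}<|x|<2^{1-k}\}$, $k\geq1$, this is a dilation or an inversion onto $\{1<|x|<2\}$, with conformal factor comparable to $2^k$. If $x\in A_k$, $y\in A_l$ and $0\le l\le k$, then $|\phi(x)-\phi(y)|\aleq2^l|x-y|$. By a change of variables, for $k\geq1$,
\[
 \iint_{A_k\times A_l}c_{g\circ\phi}K\aleq2^{l(n+sp)}\,2^{-kn-ln}\,\E(g,B(2)).
\]
This is summable because $sp<n$. So $\E(g\circ\phi,L)\aleq\E(g,L)$ whenever $L\supset B(2)$.

\emph{Step 2: if $B$ is a ball, $\Sigma\cap\partial B$ is finite and $\mu(\partial B)=0$, then $\nu(B)=0$.}
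Let $\Sigma\cap\partial B=\{z_1,\dots,z_k\}$. Let $\delta$ be so small that the balls $B(z_i,2\delta)$ are disjoint, and set $L=\{\dist(\cdot,\partial B)<3\delta\}$ and $B'=B\setminus L$. Choose a cutoff function $\chi$ which is $1$ on $B'$ and $0$ outside $B\cup L$. We can arrange that the closure of $\{0<\chi<1\}$ meets $\Sigma$ only inside $\bigcup_iB(z_i,\delta)$.

Outside these balls the distance of $\bar u_j=u_j+\chi(v-u_j)$ from $\n$ tends uniformly to zero. Let $\phi$ now be the composition of the maps of Step 1, translated and scaled to the balls $B(z_i,\delta)$. Then $v_j=\pi\circ\bar u_j\circ\phi$ is defined for large $j$. It equals $v$ on $B'$ and $u_j$ outside $B\cup L$. By Step 1 and \eqref{eq:product},
\[
 \limsup_{j}\E(v_j,L)\le C(k)\,\mu(\overline L).
\]
Now use $\E(u_j,B\cup L)\le\E(v_j,B\cup L)$. The interactions between $B'$ and the complement of $B\cup L$ have the same limit on both sides. Therefore
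\[
 \limsup_j\iint_{B'\times B'}(c_{u_j}-c_v)K\le C(k)\,\mu(\overline L).
\]
The negative part of the integrand tends to zero in $L^1$, by dominated convergence. Hence $\nu(\operatorname{int}B')\le C(k)\mu(\overline L)$, and we let $\delta\to0$.

Step 2 shows that $\nu$ is supported in $\Sigma$. If $\kappa\le1$, then $\Sigma$ has locally finite length, so almost every sphere around the origin meets it in a finite set. Thus $\nu=0$ in this case.

\emph{Step 3: the case $1<\kappa<2$.} Since $\nu\ll\Hm^\kappa$, for $\nu$-almost every $z$ we have $z\in\Sigma$ and $\theta_v(z,r)\to0$. Fix such a point. After translating and scaling we may assume that $z=0$ and $\mu(\partial B(1))=0$.

For every $\delta>0$, $(c_{u_j}-c_v)K$ tends to zero in $L^1(B(1)^*\cap\{|x-y|>\delta\})$. By \eqref{eq:psi}, the nondecreasing functions $\Theta$ of the maps $u_j$ therefore converge to
\[
 r^{-\kappa}\iint_{B(1)^*}\Psi\Big(\frac xr,\frac yr\Big)c_vK+2r^{-\kappa}\int_{B(1)}w\Big(\frac xr\Big)d\nu+C_0\Lambda r^{2-\kappa}.
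\]
The first term is bounded by $C\sum_{k\geq0}2^{-k(2-\kappa)}\theta_v(0,2^kr)$ in absolute value, so it tends to zero with $r$. It follows that $r^{-\kappa}\int_{\R^n}w(x/r)\,d\nu$ has a finite limit $a$ as $r\to0$.

Let $\nu_r$ be the image of $r^{-\kappa}\nu$ under $x\mapsto|x|^2/r^2$. Then $\nu_r([0,t])\le Mt^{\kappa/2}$ and
\[
 \int\frac{d\nu_r(t)}{\lambda+t}\to a\,\lambda^{\kappa/2-1}\qquad\text{for every }\lambda>0 .
\]
A measure is determined by its Stieltjes transform, so $\nu_r$ converges to a multiple of $t^{\kappa/2-1}dt$. Thus $\lim_{r\to0}r^{-\kappa}\nu(B(r))$ exists. It is finite, and it is positive since $0\in\Sigma$. By Marstrand's theorem, $\nu=0$.
\end{proof}

The remaining statements about minimizers are local. So from now until the end of Section~\ref{s:sing} we may assume in the proofs that $u$ is minimizing in $B(4)$, with $\theta_u(0,4)<\infty$. Constants may now depend on $u$. For $z\in B(2)$ let $\Theta(z,r)$ be the function of Theorem~\ref{th:mono} for $u_{z,1}$, with a common $\Lambda$.

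Let $|z_j|\le1$ and $r_j\to0$. By \eqref{eq:morrey}, Theorem~\ref{th:compact} applies to $u_{z_j,r_j}$. We call any limit $v$ a \emph{blow-up}. If $z_j=z$ for all $j$, it is a \emph{tangent map} at $z$. Set
\[
 \Sigma_v:=\{y:\theta_v(y,r)\geq\eps_0\text{ for all }r>0\},\qquad\Theta_v(y,t):=\iint\Psi\,c_{v_{y,t}}K .
\]
The set $\Sigma_v$ is invariant under all dilations and translations which preserve $v$, and
\begin{equation}\label{eq:null}
 \Hm^\kappa(\Sigma_v)=0 .
\end{equation}

\begin{lemma}\label{la:blowup}
Let $v=\lim u_{z_j,r_j}$ be a blow-up, let $y_j\to y$, and let $x_j=z_j+r_jy_j$.
\begin{enumerate}
\item If $x_j\in\sing u$, then $y\in\Sigma_v$.
\item $\Theta(x_j,tr_j)\to\Theta_v(y,t)$ for every $t>0$.
\item If $\Theta(x_j,r_j)-\Theta(x_j,r_j/2)\to0$, then $v$ is homogeneous about $y$.
\end{enumerate}
\end{lemma}
\begin{proof}
Claim (1) follows from \eqref{eq:lower} and Theorem~\ref{th:compact}. Claim (2) also follows from Theorem~\ref{th:compact}: by \eqref{eq:psi} and \eqref{eq:morrey}, after rescaling the pairs outside $B(R)^*$ contribute at most $CR^{\kappa-2}$, uniformly in $j$. For (3) choose $\rho_j\in[r_j/2,r_j]$ with $\rho_j\partial_r\Theta(x_j,\rho_j)\to0$. Along a subsequence $\rho_j/r_j\to t$ and $u_{x_j,\rho_j}\to v_{y,t}$. Now apply \eqref{eq:mono} and Lemma~\ref{la:rigid}.
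\end{proof}

Since $\Theta(z,\cdot)$ is monotone and bounded, we obtain at once

\begin{corollary}\label{co:tangent}
Let $n-2<sp<n$, and let $u:\R^n\to\n$ be minimizing in $\Omega$. Then $u$ has tangent maps at every point of $\Omega$, and all of them are homogeneous. They are nonconstant exactly at the points of $\sing u$. In particular, $\sing u$ is the set of points at which $u$ is discontinuous.
\end{corollary}

\section{Monotonicity and the singular set of minimizing \texorpdfstring{$W^{s,p}$}{W(s,p)}-harmonic maps}\label{s:sing}

\begin{theorem}[Structure of the singular set]\label{th:sing}
Let $s\in(0,1)$ and $p\in(1,\infty)$. Let $\n\subset\R^N$ be a smooth compact manifold without boundary, and let $u:\R^n\to\n$ be minimizing in $\Omega$.
\begin{enumerate}
\item If $n-1\le sp<n$, then $\sing u$ has no accumulation point in $\Omega$.
\item If $n-2<sp<n-1$, then $\sing u$ is $1$-rectifiable and has locally finite $\Hm^1$-measure. Moreover, for every compact $S\subset\sing u$ there is $C$ such that $|\{\dist(\cdot,S)<\rho\}|\le C\rho^{n-1}$ for $\rho\in(0,1)$.
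\end{enumerate}
In both cases $u$ is locally H\"older continuous in $\Omega\setminus\sing u$.
\end{theorem}

These are the dimensions of Theorem~\ref{th:HL}, with $sp$ in place of $p$. Both kinds of singularities occur in the plane. The map $x/|x|$ is minimizing for $s=\frac12$, $p=2$, see \cite{MP}. For $sp<1$ and $\n=\{\pm1\}$, the map $\operatorname{sign}x_1$ is minimizing, see \cite{CRS}.

\begin{remark}
Statement (1) also holds for $n=1$. Indeed, the energy in the plane is the integral, over all lines, of the one-dimensional energies with the same $s$ and $p$. So if $u$ is minimizing in $\Omega\subset\R$, then $(x_1,x_2)\mapsto u(x_1)$ is minimizing in $\Omega\times\R$, and (2) applies to it.
\end{remark}

We work in the setting fixed before Lemma~\ref{la:blowup}, with $S:=\sing u\cap\overline{B(1)}$.

\begin{proof}[Proof of Theorem~\ref{th:sing} (1)]
Suppose that $x_j\to z$ in $S$, with $x_j\neq z$. Let $v$ be a tangent map at $z$ along $r_j=|x_j-z|$. It is homogeneous, and $\Sigma_v$ contains a unit vector. So $\Sigma_v$ contains a ray. Since $\kappa\le1$, this contradicts \eqref{eq:null}.
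\end{proof}

For (2) we follow the method of Naber and Valtorta \cite{NV}, with the quadratic form $\Q_u$ in place of their directional energies. For a finite measure $\mu$ let
\[
 \beta_\mu(z,r)^2:=\inf_{\ell}\ r^{-3}\int_{B(z,r)}\dist(y,\ell)^2\,d\mu(y),
\]
where $\ell$ ranges over affine lines. We need two results from geometric measure theory.

The first is the discrete Reifenberg theorem \cite[Theorem 3.4]{NV}, in the form of \cite[Theorem 1.1]{Miskiewicz}. Let $B(z_i,\rho_i)\subset B(2)$ be disjoint balls and let $\mu=\sum\rho_i\delta_{z_i}$. If
\begin{equation}\label{eq:reif}
 \int_{B(y,\tau)}\int_0^\tau\beta_\mu(z,t)^2\,\frac{dt}t\,d\mu(z)\le J\tau
\end{equation}
for all $B(y,\tau)\subset B(2)$, then $\mu(B(1))\le C(n)(1+\sqrt J)$.

The second is due to Azzam and Tolsa \cite{AT}. If $S$ is compact, $\mu=\Hm^1\llcorner S$ is finite, and $\int_0^1\beta_\mu(z,t)^2\,dt/t<\infty$ for $\mu$-almost every $z$, then $S$ is $1$-rectifiable.

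\begin{lemma}\label{la:beta}
There are $r_0,C>0$ such that for $z\in S$, $r\le r_0$ and every finite measure $\mu$ on $S$,
\[
 \beta_\mu(z,r)^2\le C\int_{B(z,r)}\partial_r\Theta(y,r)\,d\mu(y).
\]
\end{lemma}
\begin{proof}
Let $(f_i)$ be a sequence of test functions which contains a $C^2$-dense subset of $C_c^\infty(B(R))$ for every integer $R$. We claim that for some $k$ and $r_0$
\begin{equation}\label{eq:nondeg}
 \sum_{i\le k}\big(\Q_{u_{z,r}}(f_i\xi_1)+\Q_{u_{z,r}}(f_i\xi_2)\big)\geq\frac1k
\end{equation}
for all $z\in S$, $r\le r_0$ and all orthonormal $\xi_1,\xi_2\in\R^n$. Otherwise Theorem~\ref{th:compact} gives a blow-up $v$ with $0\in\Sigma_v$, and orthonormal $\xi_1,\xi_2$, such that $\Q_v(f\xi_1)=\Q_v(f\xi_2)=0$ for all $f$. By Lemma~\ref{la:rigid}, $\Sigma_v$ then contains a plane. This contradicts \eqref{eq:null}.

Let $\mu'$ be the image of $r^{-1}\mu\llcorner B(z,r)$ under $y\mapsto(y-z)/r$. We may assume $\mu'\ne0$. Let $\bar y$ be its barycenter, and let $\lambda_1\geq\dots\geq\lambda_n$ be the eigenvalues of $\int(y-\bar y)\otimes(y-\bar y)\,d\mu'$, with orthonormal eigenvectors $\xi_l$. Then $\beta_\mu(z,r)^2\le n\lambda_2$. For small $r_0$ the quadratic form $\Q=\Q_{u_{z,r}}$ is nonnegative on all vector fields below, and
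\[
 \int\Q\big(f_i\,(x-y)\big)\,d\mu'(y)=\mu'(\R^n)\,\Q\big(f_i\,(x-\bar y)\big)+\sum_l\lambda_l\,\Q(f_i\xi_l).
\]
Sum over $i\le k$. By \eqref{eq:nondeg} the right-hand side becomes at least $\lambda_2/k$. By \eqref{eq:mono} with center $z+ry$, the integrand on the left is at most $Cr\,\partial_r\Theta(\cdot,r)$, evaluated at $z+ry$.
\end{proof}

\begin{lemma}\label{la:pack}
There are $\delta>0$ and $D\geq1$ with the following property. Let $r\le r_0$, and let $B(z_i,\rho_i)$ be finitely many disjoint balls with $z_i\in S$, $|z_i-z_j|\le r$ and $\rho_i\le r$. If $\Theta(z_i,r)-\Theta(z_i,\rho_i)\le\delta$ for all $i$, then $\sum\rho_i\le Dr$.
\end{lemma}
\begin{proof}
Let $\mu_t=\sum_{\rho_i\le t}\rho_i\delta_{z_i}$ and $\mu=\mu_r$. The supremum $M$ of $t^{-1}\mu_t(B(y,t))$ over $y\in\R^n$ and $t\le r$ is finite. If $\beta_\mu(z_i,t)\neq0$, then $B(z_i,t)$ contains a second center. By disjointness, all centers in this ball then belong to balls of radius at most $t$. So for $\tau\le r$, Lemma~\ref{la:beta} and Fubini's theorem bound the left-hand side of \eqref{eq:reif} by
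\begin{equation}\label{eq:fubini}
 C\int_0^\tau\int_{B(y,2\tau)}\frac{\mu_t(B(z,t))}{t}\,\partial_t\Theta(z,t)\,d\mu_t(z)\,dt\le CM\delta\,\mu_\tau(B(y,2\tau))\le CM^2\delta\,\tau .
\end{equation}
For $t\le r/2$ we apply the discrete Reifenberg theorem, scaled to $B(y,2t)$, to the balls with $z_i\in B(y,t)$ and $\rho_i\le t$. It gives $\mu_t(B(y,t))\le C(1+M\sqrt\delta)\,t$. Only boundedly many balls have $\rho_i>r/2$, so by covering the same bound holds for $r/2<t\le r$. Thus $M\le C(1+M\sqrt\delta)$. For small $\delta$ this bounds $M$, and the claim follows.
\end{proof}

\begin{lemma}\label{la:two}
For $\delta,\lambda>0$ there is $\eta>0$ with the following property. Let $r\le\eta$, $E\in\R$, $z\in S$, and let $x,y\in S\cap B(z,5r)$ satisfy $|x-y|\geq\lambda r$. If
\[
 E-\eta\le\Theta(\cdot,r/2)\le\Theta(\cdot,r)\le E\qquad\text{at $x$ and at $y$},
\]
then $\Theta(z,r/2)\geq E-\delta$.
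\end{lemma}
\begin{proof}
Take counterexamples for $\eta_j\to0$, and a blow-up $v=\lim u_{z_j,r_j}$. By Lemma~\ref{la:blowup}, $0\in\Sigma_v$, the map $v$ is homogeneous about two distinct points $x'$ and $y'$, and $\Theta_v(0,\frac12)\le\Theta_v(x',\frac12)-\delta$. Composing dilations about $x'$ and $y'$, we see that $v$ is invariant under translations along the line through them. So this line does not contain $0$. But then $\Sigma_v$ contains a half-plane, which contradicts \eqref{eq:null}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:sing} (2)]
Take $\delta$ and $D$ from Lemma~\ref{la:pack}, let $\lambda=1/(2D)$, and take $\eta\le r_0$ from Lemma~\ref{la:two}. Fix $\rho\in(0,\eta)$. For $E\in\R$ let $M(E)$ be the supremum of $\rho\,\#T/r$ over all $r\in[\rho,\eta]$ and all $\rho$-separated sets $T\subset S$ such that
\[
 \operatorname{diam}T\le r\qquad\text{and}\qquad\Theta(\cdot,r)\le E\ \text{ on }T .
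\]
It is finite, and we bound it independently of $\rho$.

Take such $T$ and $r$. For $z\in T$ let $\rho_z$ be the least $t\in[\rho,r]$ with $\Theta(z,t)\geq E-\delta$, and let $\rho_z=r$ if there is none. In both cases $\Theta(z,r)-\Theta(z,\rho_z)\le\delta$. By Vitali's lemma there are disjoint balls $B(z_i,\rho_i)$, with $\rho_i=\rho_{z_i}$, such that the sets $T_i=T\cap B(z_i,5\rho_i)$ cover $T$. Lemma~\ref{la:pack} gives $\sum\rho_i\le Dr$.

If $\lambda\rho_i<\rho$, then $\rho\,\#T_i\le C\rho_i$. Otherwise $\rho_i/2\geq\rho$, and so $\Theta(z_i,\rho_i/2)<E-\delta$. By Lemma~\ref{la:two}, the part of $T_i$ on which $\Theta(\cdot,\rho_i/2)\geq E-\eta$ has diameter at most $\lambda\rho_i$. The rest of $T_i$ splits into boundedly many sets of diameter at most $\rho_i/2$. In either case
\[
 \rho\,\#T_i\le\rho_i\big(\lambda M(E)+CM(E-\eta)+C\big).
\]
Summing over $i$ we find $M(E)\le\frac12M(E)+CM(E-\eta)+C$. Now $\Theta$ is bounded, and $M(E)=0$ for $E<\inf\Theta$. After finitely many steps we obtain $M(\sup\Theta)\le C$, with $C$ independent of $\rho$.

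This proves the volume estimate. It also shows that $\mu=\Hm^1\llcorner S$ satisfies $\mu(B(z,t))\le Ct$ for all $z$ and $t$. As in \eqref{eq:fubini}, Lemma~\ref{la:beta} now yields
\[
 \int_S\int_0^{r_0}\beta_\mu(z,t)^2\,\frac{dt}{t}\,d\mu(z)\le C\int_S\int_0^{r_0}\partial_t\Theta(z,t)\,dt\,d\mu(z)<\infty .
\]
By the theorem of Azzam and Tolsa, $S$ is $1$-rectifiable.
\end{proof}

\section{Second variations and spherical harmonics: Proof of Theorem~\ref{th:mono}}\label{s:proof}
In this section we write $f=f(x)$, $\tilde f=f(y)$, $\dot f=x\cdot\nabla f$, and $c=c_u$. Let
\[
 D_x\phi:=\div_x(x\,\phi),\qquad D_y\phi:=\div_y(y\,\phi),\qquad D_\pm:=D_x\pm D_y .
\]
These operators commute with each other and with dilations. We have $D_+K=\kappa K$ and $\Lie_{fx}\phi=D_x(f\phi)+D_y(\tilde f\phi)$. For a $C^1$-function $f$ with values in a Hilbert space set
\[
 T[f]:=-D_xD_y\big(|f-\tilde f|^2K\big).
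\]
This expression contains only first derivatives of $f$, and
\begin{equation}\label{eq:T}
 |T[f]|\aleq\Big(|\dot f(x)|+|\dot f(y)|+|f-\tilde f|\,\frac{|x|+|y|}{|x-y|}\Big)^2K .
\end{equation}

The first lemma says that the second variation depends on $f$ only through the kernel $|f-\tilde f|^2$, and does so linearly.

\begin{lemma}\label{la:second}
If $u$ is radially stable in $B(2)$ and $f\in C_c^\infty(B(2))$, then $\Q_u(fx)=\iint c\,T[f]$.
\end{lemma}
\begin{proof}
Let $g=f\dot f+\kappa f^2$. Since $D_xK=\kappa K-D_yK$, we have $fD_x(fK)=gK-D_y(f^2K)$. The same holds with $x$ and $y$ interchanged. Therefore
\[
 \Lie_{fx}^2K=D_x\big(fD_x(fK)\big)+2D_xD_y(f\tilde fK)+D_y\big(\tilde fD_y(\tilde fK)\big)=\Lie_{gx}K+T[f],
\]
and $\delta\E_u(gx)=0$.
\end{proof}

Next we insert $F(\zeta)$ in place of $|f-\tilde f|^2$. The result is a first variation plus a derivative with respect to the scale.

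\begin{lemma}\label{la:identity}
We have $K\Psi=K(w+\tilde w)+\frac12D_+(KF(\zeta))$, and
\begin{equation}\label{eq:identity}
 -D_xD_y\big(KF(\zeta)\big)=\Lie_{wx}K-\tfrac12D_+(K\Psi).
\end{equation}
\end{lemma}
\begin{proof}
From $\dot w=-2w(1-w)$ we get $(x\cdot\nabla_x+y\cdot\nabla_y)\zeta=2(w+\tilde w-1)\zeta$. This gives the first claim.

Let $P=1+2x\cdot y+|x|^2|y|^2\geq0$, so that $P+|x-y|^2=1/(w\tilde w)$. The substitution $t=(1+\lambda)|x-y|^2$ yields
\[
 H:=KF(\zeta)=\int_{|x-y|^2}^\infty\frac{dt}{t^\alpha(P+t)} .
\]
Now $D_-=x\cdot\nabla_x-y\cdot\nabla_y$ satisfies $D_-P=0$ and $D_-|x-y|^2=2(|x|^2-|y|^2)$. Hence
\[
 D_-H=-2(|x|^2-|y|^2)\,w\tilde w\,K=2K(w-\tilde w),
\]
and consequently
\[
 D_-^2H=4\Lie_{wx}K-2D_+\big(K(w+\tilde w)\big).
\]
Since $-4D_xD_y=D_-^2-D_+^2$, this proves \eqref{eq:identity}.
\end{proof}

It remains to see that $F(\zeta)$ is a sum of kernels of the form $|f-\tilde f|^2$. Let $\hat x\in\Sp^n$ be the inverse stereographic image of $x$. Then $\zeta=\frac14|\hat x-\hat y|^2$. Let $Y_{lk}$ be a real orthonormal basis of spherical harmonics on $\Sp^n$, where $l$ is the degree.

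\begin{lemma}\label{la:sos}
There are $M>0$ and coefficients $b_l\gtrsim l^{-M}$, $l\geq1$, such that
\[
 F(\zeta)=\sum_{l\geq1}\sum_kb_l\,\big(Y_{lk}(\hat x)-Y_{lk}(\hat y)\big)^2 .
\]
The truncations of $Y:=(\sqrt{b_l}\,Y_{lk})_{l,k}$ converge to $Y$ in $C^1(\Sp^n,\ell^2)$.
\end{lemma}
\begin{proof}
Let $t=\hat x\cdot\hat y=1-2\zeta$, and expand $-F(\zeta)=2\sum_{l\geq0}b_l\sum_kY_{lk}(\hat x)Y_{lk}(\hat y)$. By the formulas of Funk--Hecke and Rodrigues \cite{Muller}, the $l$-th coefficient of a smooth function $g(t)$ is
\[
 \frac{C(n)}{2^l\,\Gamma(l+\frac n2)}\int_{-1}^1g^{(l)}(t)(1-t^2)^{l+\frac n2-1}\,dt .
\]
We apply this to $g=-\zeta/(1+\lambda\zeta)$ and integrate in $\lambda$. For $l\geq1$ we find
\[
 b_l=\frac{C(n)\,l!}{\Gamma(l+\frac n2)}\int_0^\infty\!\!\int_0^1\Big(\frac{\lambda\zeta(1-\zeta)}{1+\lambda\zeta}\Big)^l\,\frac{(\zeta(1-\zeta))^{\frac n2-1}}{\lambda(1+\lambda\zeta)(1+\lambda)^\alpha}\,d\zeta\,d\lambda>0 .
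\]
For $\frac1{4l}\le\zeta\le\frac1{2l}$ and $l^2\le\lambda\le2l^2$ the $l$-th power in the integrand is at least $e^{-4}/2$. This gives the polynomial lower bound.

The expansion of a continuous zonal function with nonnegative coefficients converges uniformly, see Schoenberg \cite{Schoenberg}. The sums $\sum_kY_{lk}^2$ are constant and $F(0)=0$, so the stated formula follows. By \eqref{eq:psi} its partial sums are bounded by $C|\hat x-\hat y|^2$. Hence $\sum_lb_l\sum_k|\nabla Y_{lk}|^2\le C$. Each inner sum is constant on $\Sp^n$, so this series converges uniformly as well.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{th:mono}]
A subscript $r$ means that the arguments are divided by $r$. Let $\Theta_0(r)=\Theta(r)-C_0\Lambda r^{2-\kappa}$, and let $Z(x)=Y(\hat x)-Y(\hat\infty)$. Then $|Z-\tilde Z|^2=F(\zeta)$, and
\begin{equation}\label{eq:Z}
 |Z_r(x)|+|x|\,|\nabla Z_r(x)|\aleq\min\{1,r/|x|\}.
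\end{equation}
By \eqref{eq:T}, $|T[Z_r]|\aleq K$. Also $|\Lie_{w_rx}K|\aleq K$. Since $D_+(K\Psi_r)=-r^{\kappa+1}\partial_r(r^{-\kappa}\Psi_r)K$, Lemma~\ref{la:identity} shows that $\Theta_0$ is of class $C^1$, with
\begin{equation}\label{eq:derivative}
 \tfrac12r^{\kappa+1}\Theta_0'(r)=\iint_{B(1)^*}c\,T[Z_r]-\iint_{B(1)^*}c\,\Lie_{w_rx}K .
\end{equation}

\emph{Step 1: cutting off.} Let $\eta\in C_c^\infty(B(2))$ equal $1$ on $B(1)$, and let $r\le1$. We claim that
\begin{equation}\label{eq:cut}
 \Big|\tfrac12r^{\kappa+1}\Theta_0'(r)-\iint c\,T[\eta Z_r]\Big|\aleq r^2\Lambda .
\end{equation}
The field $(1-\eta)w_rx$ has Lipschitz constant at most $Cr^2$ on $\R^n$, and so has $\eta w_rx$ outside $B(1)$. Hence the last integral in \eqref{eq:derivative} differs from $\delta\E_u(\eta w_rx)=0$ by at most $Cr^2\E(u,B(2))$.

Next we compare $1_{B(1)^*}T[Z_r]$ with $T[\eta Z_r]$. They agree on $B(1)\times B(1)$, and both vanish outside $B(2)^*$. If $|x|,|y|\geq\frac12$, both are bounded by $Cr^2K$, by \eqref{eq:T} and \eqref{eq:Z}. Up to symmetry there remains the region $|x|<\frac12$, $|y|\geq1$. There
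\[
 T[\eta Z_r]-T[Z_r]=-D_xD_y\Big(\big(2(1-\tilde\eta)\,Z_r\cdot\tilde Z_r-(1-\tilde\eta^2)|\tilde Z_r|^2\big)K\Big),
\]
which by \eqref{eq:Z} is bounded by $Cr^2|x|^{-1}|y|^{-n-sp}$. With $a=(u)_{B(1)}$, this region contributes at most
\[
 Cr^2\int_{B(1/2)}\frac{|u(x)-a|^p+\|u-a\|_*^p}{|x|}\,dx\aleq r^2\Lambda .
\]
Here we used \eqref{eq:poincare}, $n\geq2$, and the fact that the mean value of $|u-a|^p$ on $B(2^{-k})$ is at most $C(1+k)^p\Lambda$. This proves \eqref{eq:cut}.

Since $\kappa<2$, we can now fix $C_0$ so that
\begin{equation}\label{eq:lowerderivative}
 r\,\Theta'(r)\geq2r^{-\kappa}\iint c\,T[\eta Z_r].
\end{equation}

\emph{Step 2: stability.} For $P\in C^1(\Sp^n)$ let
\[
 q(P):=\iint c\ T\big[\eta\,\big(P(\widehat{x/r})-P(\hat\infty)\big)\big].
\]
This quadratic form does not change when constants are added to $P$. It is continuous on $C^1(\Sp^n)$ by \eqref{eq:T}, and nonnegative by Lemma~\ref{la:second}. By Lemma~\ref{la:sos},
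\[
 \iint c\,T[\eta Z_r]=\sum_{l\geq1}\sum_kb_l\,q(Y_{lk})\geq0 .
\]
So $\Theta$ is nondecreasing.

Let $f\in C_c^\infty(B(R))$ and $r\le1/R$. Write $f(x)=P(\hat x)$ with $P=\sum P_{lk}Y_{lk}\in C^\infty(\Sp^n)$. Then $q(P)=\Q_u(f_rx)=r^\kappa\Q_{u_{0,r}}(fx)$. As $\sqrt q$ is a seminorm, the Cauchy--Schwarz inequality gives
\[
 q(P)\le\Big(\sum_{l\geq1}\sum_k\frac{P_{lk}^2}{b_l}\Big)\Big(\sum_{l\geq1}\sum_kb_l\,q(Y_{lk})\Big).
\]
If $2k_0\geq M$, the first factor is at most $C(R)\|f\|_{C^{k_0}}^2$. Together with \eqref{eq:lowerderivative} this is \eqref{eq:mono}.

\emph{Step 3: the energy bound.} Let
\[
 A(r)=r^{-\kappa}\iint_{B(1)^*}(w_r+\tilde w_r)\,cK,\qquad G(r)=r^{-\kappa}\iint_{B(1)^*}F(\zeta_r)\,cK .
\]
By Lemma~\ref{la:identity}, $\Theta_0=A-\frac12rG'$. By \eqref{eq:psi}, $|\Theta_0|\aleq A$ and $0\le G\le C_1A$. Fix $\rho\le1$. By monotonicity,
\begin{equation}\label{eq:ode}
 A(r)-\tfrac12rG'(r)\le E:=C\big(A(\rho)+\rho^{2-\kappa}\Lambda\big)\qquad\text{for }r\le\rho,
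\end{equation}
where we take $C\geq1$. Thus $G'>0$ wherever $G>C_1E$. Since $G(\rho)\le C_1E$, it follows that $G\le C_1E$ on $(0,\rho]$. Integrating \eqref{eq:ode} we get $\int_r^{2r}A(t)\,dt/t\aleq E$ for $r\le\rho/2$. The function $r^\kappa A(r)$ is nondecreasing, so $A\aleq E$ on $(0,\rho]$.

Finally, $\theta_u(0,r)\le2A(r)$ and $A(\rho)\le4\rho^{-\kappa}\theta_u(0,1)$. This proves \eqref{eq:morrey}. The case $\rho=1$ gives $|\Theta|\aleq\Lambda$.
\end{proof}

\appendix
\section{A spiral below the threshold: Proof of Proposition~\ref{pr:spiral}}\label{s:spiral}
Here $b:=\kappa/2>1$. We write $\sigma=sp$, so that $\alpha=\sigma+b$. Let $x=e^t\omega$, $y=e^{t'}\omega'$, $\tau=t-t'$ and $\xi=\omega\cdot\omega'$. Then
\[
 K\,dx\,dy=e^{b(t+t')}\,k\,dt\,dt'\,d\omega\,d\omega',\qquad k:=(2\cosh\tau-2\xi)^{-\alpha}.
\]
Let $\langle\phi\rangle=\int_\R\int_{\Sp^{n-1}}\phi\,k\,d\omega'\,d\tau$. For functions $g(\tau,\xi)$ which are even in $\tau$ set
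\[
 I(g)=\langle g_\tau\sinh b\tau\rangle,\quad J(g)=\langle g_{\tau\tau}\cosh b\tau-|g_{\tau\tau}|\rangle,\quad\|g\|=\langle(|g_\tau|+|g_{\tau\tau}|)\cosh b\tau\rangle .
\]
The functional $I$ is linear, and $J$ is concave and positively homogeneous. Both are continuous in the seminorm $\|\cdot\|$.

\begin{lemma}\label{la:criterion}
Let $u(e^t\omega)$ be periodic in $t$ and define a smooth embedding of $\Sp^1\times\Sp^{n-1}$, with image $\n$. Suppose that $c_u=g(\tau,\xi)$, with $I(g)=0$ and $J(g)\geq0$. Then $u$ is a $W^{s,p}$-harmonic map into $\n$, and it is radially stable in every ball $B(R)$.
\end{lemma}
\begin{proof}
Since $p>\sigma+2$, we have $\int|u(x)-u(y)|^{p-2}K\,dy\aleq|x|^{-\sigma}$. So $u$ has locally finite energy, and $\div_s(|d_su|^{p-2}d_su)$ is given by an absolutely convergent integral. Its scalar product with $\partial_tu$ is a multiple of $|x|^{-\sigma}\langle g_\tau e^{-b\tau}\rangle=-|x|^{-\sigma}I(g)=0$. Its scalar products with the angular derivatives of $u$ vanish by rotational symmetry. These derivatives span $T_u\n$, so $u$ is $W^{s,p}$-harmonic.

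The function $c_u$ is of class $C^2$ in $(t,t')$ and vanishes to order $p$ on the diagonal, so we may integrate by parts in $t$ and $t'$. This gives $\delta\E_u(fx)=2I(g)\int fe^{2bt}\,dt\,d\omega=0$. The proof of Lemma~\ref{la:second} uses only this fact. With $h=e^{bt}f$ it yields
\[
 \Q_u(fx)=\int g_{\tau\tau}\big(h^2e^{-b\tau}+\tilde h^2e^{b\tau}-2h\tilde h\big)k\,dt\,dt'\,d\omega\,d\omega'\geq2J(g)\int h^2\,dt\,d\omega\geq0 .\qedhere
\]
\end{proof}

\begin{proof}[Proof of Proposition~\ref{pr:spiral}]
\emph{Step 1: an interaction between distant scales.} Let $0\le\psi\in C_c^\infty(0,1)$ be nonzero. Choose $\chi_0,\chi_1\in C_c^\infty(-1,1)$ with $\int\chi_i(\xi)\xi^j\,d\omega'=\delta_{ij}$ for $i,j\in\{0,1\}$. For large $T$ consider
\[
 g=\psi(|\tau|-T)\big(a\chi_0(\xi)+\chi_1(\xi)\big),\qquad m_j=\int\psi(\tau-T)e^{-(\sigma+j)\tau}d\tau\approx e^{-(\sigma+j)T}.
\]
As $\tau\to\infty$, both $2k\cosh b\tau$ and $2k\sinh b\tau$ equal $e^{-\sigma\tau}(1+2\alpha\xi e^{-\tau}+O(e^{-2\tau}))$. So for $|a|\le1$,
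\begin{align*}
 I(g)&=a\sigma m_0+2\alpha(\sigma+1)m_1+O(m_2),\\
 J(g)&=a\sigma^2m_0+2\alpha(\sigma+1)^2m_1+O(m_2)+O(e^{-(\sigma+b)T}).
\end{align*}
The affine function $a\mapsto I(g)$ changes sign at some $a=O(e^{-T})$. At this value $J(g)=2\alpha(\sigma+1)m_1+o(m_1)>0$. This is where $b>1$ is needed.

Changing $a$ slightly we obtain $g^+$ and $g^-$ with
\begin{equation}\label{eq:open}
 I(g^+)>0>I(g^-),\qquad J(g^\pm)>0 .
\end{equation}
These inequalities persist when $g^\pm$ are extended periodically in $\tau$, with a sufficiently large period $2\pi/\lambda$.

\emph{Step 2: positive coefficients.} Let $Y_{li}$ now be an orthonormal basis of spherical harmonics on $\Sp^{n-1}$, and let $Z_l(\xi)=\sum_iY_{li}(\omega)Y_{li}(\omega')$. Let $\mathcal C$ be the convex cone of finite sums
\begin{equation}\label{eq:cone}
 g=-(2-2\xi)^{\frac p2-1}\sum_{l\geq0,\,j\geq1}a_{lj}Z_l(\xi)\cos j\lambda\tau,\qquad a_{lj}\geq0 .
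\end{equation}
Since $\int k\cosh b\tau\,d\tau\aleq(1-\xi)^{1/2-\alpha}$,
\begin{equation}\label{eq:weighted}
 \big\|(2-2\xi)^{\frac p2-1}h(\xi)\cos j\lambda\tau\big\|\aleq j^2\int_{\Sp^{n-1}}(1-\xi)^{\frac{p-n-\sigma-1}2}|h(\xi)|\,d\omega' .
\end{equation}
Expand $g^\pm$ in a Fourier series in $\tau$. The term with $j=0$ has seminorm zero. Approximating the other coefficients by polynomials, we see that $g^\pm$ are limits of sums \eqref{eq:cone} with real $a_{lj}$.

The weight in \eqref{eq:weighted} is continuous and vanishes at $\xi=1$. So the Poisson kernel $\sum_l\varrho^lZ_l$ tends to zero in this weighted norm as $\varrho\to1$. In other words, $-Z_l$ is a limit of positive combinations of the remaining $Z_{l'}$. Hence $g^\pm$ lie in the closure of $\mathcal C$. We may therefore assume that \eqref{eq:open} holds with $g^\pm\in\mathcal C$, both having $a_{01}>0$. By concavity, $J>0$ on the segment between them.

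\emph{Step 3: the target.} For $g$ on this segment and $\eps\in(0,1)$ let
\[
 \Phi(t,\omega)=\Big(\sqrt{a_{lj}/2}\ e^{\mathrm ij\lambda t}\,Y_{li}(\omega)\Big)_{l,j,i},\qquad u(e^t\omega)=\big(\omega,\sqrt\eps\,\Phi(t,\omega)\big).
\]
Since $a_{01}>0$, this is an embedding of $\Sp^1\times\Sp^{n-1}$. Dilations of the domain act on $u$ by rotations of the ambient space, and $u$ is not homogeneous. We have
\[
 c_u=(2-2\xi+\eps W)^{p/2},\qquad W=|\Phi(t,\omega)-\Phi(t',\omega')|^2=\text{const}-\sum a_{lj}Z_l(\xi)\cos j\lambda\tau .
\]
As $\eps\to0$, the first two $\tau$-derivatives of $\frac2{p\eps}c_u$ converge pointwise to those of $g$, uniformly on the segment. They are bounded by $C\min\{1,\tau^2+1-\xi\}^{p/2-1}$, which is integrable against $k\cosh b\tau$. So $\|\frac2{p\eps}c_u-g\|\to0$, uniformly on the segment.

Fix a small $\eps$. Then $J(c_u)>0$ along the whole segment, while the continuous function $I(c_u)$ changes sign on it. At a zero of $I(c_u)$, Lemma~\ref{la:criterion} applies.
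\end{proof}

\end{document}
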